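\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\ch}{\mathrm{ch}}
\begin{document}

\title{Lagrangian fibrations from singular lagrangian subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the relative Picard variety of a complete family of lagrangian
subvarieties of a projective symplectic manifold extends to a lagrangian
fibration on a projective symplectic variety. The members may cross
themselves in codimension two and have arbitrary singularities in codimension
three; a spin condition is imposed on their smooth locus.
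\end{abstract}

Let $(X,\sigma)$ be a projective holomorphic symplectic manifold of dimension
$2n$, and let $Z\subset X$ be a lagrangian subvariety. For $X$ irreducible and
$Z$ a torus, Beauville \cite{B} asked if $Z$ is a fiber of a lagrangian
fibration. Amerik \cite{A} found an almost holomorphic fibration in dimension
four, and the question was settled in \cite{GLR,HW,Mat}. The SYZ conjecture,
its numerical counterpart, has recently been proved as well \cite{EM,O}.

The deformations of other lagrangian subvarieties do not fiber $X$. Donagi and
Markman \cite{DM} discovered that a smooth $Z$ still gives a lagrangian
fibration, on another, usually non-compact, symplectic manifold: the relative
Picard variety of its deformations. Beauville's question then becomes the
following one: {\it does this fibration extend to a compact symplectic
variety?} Markman \cite{Ma} proposed this as a source of new symplectic
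varieties. The answer is positive for curves on K3 surfaces \cite{Mu}, for Fano
surfaces of cubic threefolds \cite{LSV}, and for surfaces of planes on cubic
fivefolds \cite{LLX}. The general criteria of Sacc\`a \cite{Sa} and of Liu, Liu
and Xu \cite{LLX} assume that the fibration has already been extended
symplectically over the codimension one points of the base, which calls for a
study of the degenerate members.

Here we give a positive answer with no information on the degenerate members,
and we allow the general member to be singular too. Let $B$ be the
normalization of an irreducible closed subvariety of the Chow variety of $X$,
whose general point is a reduced irreducible lagrangian subvariety $Z$ with
resolution $\widetilde Z$. We suppose that the family is {\it complete}:
$$\dim B=q:=h^{1,0}(\widetilde Z)>0 .$$
The question makes no sense without this equality, and for the deformations of
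a smooth $Z$ it is Voisin's theorem \cite{V}. We make two assumptions on the
general member.

\smallskip

(S) {\it $Z$ is smooth in codimension one, and outside of a subset of
codimension at least three in $Z$ its local analytic branches are smooth.}

(W) {\it The image of $w_2(Z_{reg})$ in $H^2(Z_{reg},\C^*)$ is the restriction
of a torsion class $\alpha\in H^2(X,\C^*)$.}

\smallskip

\noindent Condition (W) holds if $Z_{reg}$ is spin, or if its canonical class
comes from $H^2(X,\Q)$. We have not been able to remove it. Under these
assumptions we prove that the relative Picard variety of the $\widetilde Z$'s
has a projective symplectic compactification fibered over $B$ (Theorem 6).

The point is to show that a certain canonical divisor vanishes. We deform $X$
in a non-commutative direction. A compactification of the relative Picard
variety follows this deformation, and the period of its two-form moves in a
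positive direction. Since the canonical class has to remain a Hodge class, it
has degree zero. The idea of deforming moduli of lagrangian sheaves along with
the derived category of $X$ is due to Markman \cite{Ma}; see also \cite{Be}.

\smallskip

Fix a projective embedding of $X$, and write $h$ both for the Fubini--Study
form and for its class. Let $B^\circ\subset B$ be a smooth dense open subset
over which the $Z_b$ satisfy (S), have a simultaneous resolution and have
topologically constant smooth loci. A vector $v\in T_bB$ gives a holomorphic
one-form $\eta_v=\iota_v\sigma$ on $\widetilde Z_b$. For general $b$ the map
$v\mapsto\eta_v$ is injective, hence bijective, and we assume this on all of
$B^\circ$. Let $P^\circ\to B^\circ$ be the abelian scheme with fibers
$\mathrm{Pic}^0(\widetilde Z_b)$, and $\mathcal P$ the normalized Poincar\'e
class, a $\Q$-divisor class. The fibers are polarized by
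$\vartheta=-\frac12\int_{\widetilde Z_b}\mathcal P^2h^{n-1}$.

Contraction with $\sigma^{-1}$ is an isomorphism
$\Lambda:\Omega_X^{n+1}\to\Omega_X^{n-1}$; we normalize it by
$[\Lambda,\sigma]=n-p$ on $\Omega^p_X$. Put
$$\gamma=\Lambda^{-1}(h^{n-1})\in H^{n+1,n-1}(X).$$
The Lefschetz decomposition with respect to $\sigma$ shows that
$\gamma=\sigma h^{n-1}+\sigma^2y$ for some $y$. Integrating
$\mathcal P\cdot\gamma$ over the $\widetilde Z_b$ gives a two-form $\tau$ on
$P^\circ$. As it is induced by an algebraic correspondence, it is holomorphic
on every smooth compactification.

\medskip

{\bf Fact:} {\it The fibers of $P^\circ\to B^\circ$ are isotropic for $\tau$,
and up to a constant factor $\tau$ pairs $v\in T_bB$ with
$e\in H^1(\cO_{\widetilde Z_b})$ to $\int\eta_v\wedge e\wedge h^{n-1}$.
In particular $\tau$ is symplectic.}

\medskip

Indeed, on the total space of the family each term of $\sigma$ contains a
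differential from the base, and each term of $\sigma^2$ contains two. For
smooth $Z$ this is the form of Donagi and Markman.

Let $\ell$ be the current on $B$ obtained by integrating $h^{n+1}$ over the
members of the family. Its class is ample, and its local potentials, the Mahler
measures of the Chow forms, are continuous. We omit pullbacks from the
notation when no confusion can arise.

\medskip

{\bf Lemma 1:} {\it There is a constant $c_0>0$ with the following property.
Let $S$ be a projective manifold with a generically finite morphism $\phi$ onto
a compactification of $P^\circ$, which in turn maps to a birational model
$B'\to B$. Let $\omega$ be a nef $(1,1)$-class on $S$ such that
$\omega-c\,\phi^*\vartheta$ is nef on the general fibers of $S\to B$, where
$c>0$. Then every effective $\Q$-Cartier divisor $D$ on $B'$ satisfies}
$$D\cdot\omega(\tau\bar\tau)^{q-1}\ \geq\ cc_0\,D\cdot\ell^{q-1}.$$

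{\it Proof:} We may suppose that $B'$ is smooth, that $D$ is integral and that
$\omega$ is a K\"ahler form. Let $\varpi$ be the $(1,1)$-form on $B^\circ$ of
the metric $\|v\|^2=\int i\eta_v\wedge\bar\eta_v\wedge h^{n-1}$. The form $\ell$
is, up to a constant, the $L^2$-metric on normal vector fields. Since $\sigma$
is non-degenerate and $X$ is compact, $\ell\leq C\varpi$ on $B^\circ$ for some
constant $C$.

By the Fact, $\tau$ identifies the dual of $\varpi$ with a fixed multiple of
$\vartheta$. Over a smooth germ of hypersurface $T\subset B^\circ$, the form
$\tau$ has one-dimensional kernel, spanned on each fiber by a translation field
$e$ of $\vartheta$-length one. Hence the fiber integral of
$\omega(\tau\bar\tau)^{q-1}$ over $T$ is a fixed positive multiple of
$\hat\omega(e,\bar e)\,\varpi^{q-1}|_T$, where $\hat\omega$ is the invariant
hermitian form representing $\phi_*(\omega|_{S_b})$. By assumption
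$\hat\omega\geq c\vartheta$. So, over a Zariski open subset of $B$, this fiber
integral is at least $cc_0\,\ell^{q-1}|_T$.

Apply this to $T=\{z=\epsilon\}$, where $z$ is a local equation of $D$ and
$\epsilon$ is general, and integrate against a cut-off function. As
$\epsilon\to0$, both sides tend to the corresponding integrals over $D$; on the
right this uses the continuity of the potentials of $\ell$. A partition of
unity finishes the proof.

\medskip

The deformation we are going to construct is formal, need not be projective,
and may have a reducible special fiber. The next lemma deals with the unwanted
components. As in Koll\'ar's paper \cite{K}, a minimal model program on the
special fiber is extended to the total space; termination is proved in the
manner of \cite[Section 4]{BCHM}. Local statements on formal schemes are read on
the excellent schemes $\mathrm{Spec}\,A$ attached to affine charts
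$\mathrm{Spf}\,A$, over which projective morphisms algebraize. The basic theorems
of the minimal model program hold for such morphisms by \cite{LM}.

\medskip

{\bf Lemma 2:} {\it Let $\fM$ be a connected regular formal scheme, proper and
flat over $\C[[s]]$, whose special fiber $Y$ is a projective reduced simple
normal crossing divisor of dimension $d$. Let $H$ be ample on $Y$, and let
$\Gamma\in H^{2d-2}(Y,\mathbb R)$ be non-negative on all subvarieties of
dimension $d-1$. Let $S$ be a component of $Y$ with $K_S$ pseudoeffective. Let
$t>0$ be rational, and let $M$ be a nef $\Q$-divisor on a smooth birational model
$S'\to S$ such that $K_{S'}+tH-M$ is $\Q$-effective. Then}
$$\int_{S'}M\cdot\Gamma\ \leq\ \int_Y(K_{\fM}+tH)\cdot\Gamma .$$

{\it Proof:} Starting from $(\fM,Y,H)$, we construct dlt pairs $(\fM_k,Y_k)$,
where $Y_k=\mathrm{div}(s)$ is projective with $\Q$-Cartier components, and
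$\Q$-line bundles $H_k$ on $Y_k$. Write $K_k=K_{\fM_k}$, and let $t_k$ be the
least non-negative number for which $K_k+t_kH_k$ is nef on $Y_k$. We stop when
$t_k\leq t$.

Suppose that $t_k>t$. The scheme $Y_k$ is semi log canonical. By the cone theorem
and the bound on the lengths of extremal rays \cite{F}, $t_k$ is rational and
there is a $K_k$-negative extremal contraction $\psi:Y_k\to Y'$ such that
$K_k+t_kH_k$ comes from $Y'$. Since $R^1\psi_*\cO_{Y_k}=0$ by \cite{F}, the
sheaves $\psi_*(\cO_{\fM_k}/s^j)$ define a flat formal deformation $\fM'$ of
$Y'$. We get a contraction $\fM_k\to\fM'$ with $-K_k$ relatively ample. The
transform of $S$ is not covered by $K_k$-negative curves. So the contraction is
birational, and its exceptional locus does not contain that transform.

Let $\fM_{k+1}$ be the relative canonical model over $\fM'$. Its special fiber
is projective over $Y'$. Any $\Q$-Cartier divisor on $\fM_k$ is, locally over
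$\fM'$, the sum of a pullback and a multiple of $K_k$, so its transform is
$\Q$-Cartier. On a common resolution, $E_k=K_k-K_{k+1}$ is effective, is
exceptional over $\fM_{k+1}$, and its support contains the preimage of the
exceptional locus of the contraction. As usual the new pair is dlt. Define
$H_{k+1}$ by requiring $K_{k+1}+t_kH_{k+1}$ and $K_k+t_kH_k$ to come from the same
class on $Y'$. Then $t_{k+1}\leq t_k$. On the special fiber $\widetilde Y$ of a
common resolution of $\fM_0,\dots,\fM_k$ we have, for all $x\in\Q$,
\begin{equation}\label{mmp}
K_0+xH\ \sim_\Q\ K_k+xH_k+\sum_{j<k}(1-x/t_j)E_j .
\end{equation}

Suppose that the process is infinite. Let $V$ be a component of $Y$ which is
never contracted, with transforms $V_k$. Choose a small rational $\epsilon>0$
such that $tH-\epsilon V$ is ample on $Y$. Choose general effective
$\Q$-divisors $A_V\sim_\Q(tH-\epsilon V)|_V$ and $H_V\sim_\Q H|_V$, so that the
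boundaries
$$\Delta^{(k)}=(1-\epsilon)(Y-V)|_V+A_V+(t_k-t)H_V\ \leq\ \Delta^{(0)}$$
are klt. As $Y$ is principal, $K_V+\Delta^{(k)}\sim_\Q(K_0+t_kH)|_V$. By
(\ref{mmp}), the equality
$$K_V+\Delta^{(k)}=K_{V_k}+\Delta_k+\sum_{j<k}(1-t_k/t_j)E_j$$
on the transform of $V$ in $\widetilde Y$ defines a divisor $\Delta_k$ on $V_k$
with $K_{V_k}+\Delta_k$ nef.

The class $t_kH_k-\epsilon V_k$ is the sum of the nef class $t_kH-\epsilon V$ and
of a divisor exceptional over $\fM_k$. This divisor is effective by the
negativity lemma. Adjunction now shows that $\Delta_k$ is the sum of the
transform of $A_V$ and an effective divisor. Hence every prime divisor of $V_k$
has non-positive discrepancy over the klt pair $(V,\Delta^{(0)})$. There are
finitely many exceptional divisors with this property, so all the $V_k$ are
birational contractions of one log resolution $V^\sharp$. Put on $V^\sharp$ the
boundary with the coefficients of $\Delta_k$ on the divisors that survive on
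$V_k$, and the positive parts of the crepant coefficients of $\Delta^{(k)}$ on
the others. Then $V_k$ is a weak log canonical model of this pair. These
boundaries contain the big and nef divisor $A_V$ and are bounded by a fixed klt
boundary. By \cite[Theorem E]{BCHM}, only finitely many birational models occur
among the $V_k$.

Pass to a subsequence along which $V_k$ is constant. We have
$K_k|_{V_k}=K_{V_k}+C_k$ with $C_k$ reduced and decreasing, so $C_k$ is eventually
constant. Thus $E_j$ restricts to zero on the transform of $V$ for large $j$,
which means that the $j$-th exceptional locus misses $V_j$. This cannot hold for
all the surviving components at once. So the process stops, and we reach a model
on which $L=K_k+tH_k$ is nef.

Take $x=t$ in (\ref{mmp}), multiply by $\Gamma$ and integrate over the cycle
$[\widetilde Y]$. The vertical components of the $E_j$ contribute zero, because
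$\widetilde Y$ is principal. The horizontal ones contribute non-negatively, and so
does $L$ on each component of $\widetilde Y$. We may assume that $S'$ dominates
the transform of $S$ in $\widetilde Y$, and we get
$\int_{S'}L\cdot\Gamma\leq\int_Y(K_\fM+tH)\cdot\Gamma$. Finally,
$H_k-H=\sum E_j/t_j$ is effective. So, by adjunction, the direct image of
$L-K_{S'}-tH$ on $S_k$ is $\Q$-effective, and therefore so is that of $L-M$.
Since $M$ is nef, the negativity lemma shows that $L-M$ itself is $\Q$-effective.
This gives the inequality.

\medskip

We now quantize $X$. Put $R=\C[[\hbar]]$ and let $\nu$ be a complex number, to
be taken outside of a countable set. Let $\cA$ be the canonical deformation
quantization algebroid of $X$ over $R$ \cite{PS}, twisted by the class
$\alpha\cdot\exp(\nu\hbar\bar\sigma)\in H^2(X,R^*)$. Coherent modules over
$\cA/\hbar$ are $\alpha$-twisted coherent sheaves. Since $\alpha$ is given by a
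locally constant cocycle of roots of unity, twisting changes none of the local
formulas for Atiyah classes and Hochschild (co)homology, and twisted sheaves have
rational Chern characters. The class of $\cA/\hbar^2$ in
$HH^2(X)=H^0(\wedge^2T_X)\oplus H^1(T_X)\oplus H^2(\cO_X)$ is
\begin{equation}\label{xi}
\xi=(a\sigma^{-1},\ 0,\ \beta+a'\nu\bar\sigma),
\end{equation}
where $a,a'\in\C^*$ and $\beta$ do not depend on $\nu$. The middle term vanishes
because the local models of the canonical algebroid are glued compatibly with the
anti-involution sending $\hbar$ to $-\hbar$.

\medskip

{\bf Lemma 3:} {\it Let $Z=Z_b$ with $b\in B^\circ$. There is a twisted line
bundle $L_0$ on $Z_{reg}$, with rational Chern class $K_{Z_{reg}}/2$, such that
for every flat line bundle $N$ on $Z_{reg}$ there is a coherent $\cA$-module
$\cM$ without $\hbar$-torsion with the following properties:

a) $\cM/\hbar\cM$ is a pure sheaf supported on $Z$, equal to $L_0\otimes N$ away
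from $Z_{sing}$;

b) the $R$-module $\mathrm{Ext}^1(\cM,\cM)$ has rank at most $2q$.}

\medskip

{\it Proof:} By D'Agnolo and Schapira \cite{DS} (see also \cite{GS}), a
lagrangian submanifold carries a simple module over the canonical algebroid,
twisted by the gerbe of square roots of its canonical bundle, whose symbols are
the half-forms. On $Z_{reg}$ this gerbe cancels our twist, by (W) and because
$\bar\sigma$ restricts to zero. Tensoring with the local system $N$, we obtain a
simple $\cA$-module $\cM^\circ$ on $U=X\setminus Z_{sing}$. Put
$\cM=j_*\cM^\circ$, where $j:U\to X$ is the inclusion.

Near a point where the branches of $Z$ are smooth, $Z_{sing}$ has simply
connected complement in each branch. There $\cM^\circ$ is the restriction of the
sum of the standard modules of the branches, and $\cM$ is this sum by Hartogs'
theorem. Near any other point, choose Darboux coordinates $(x,p)$ such that $x$
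is finite on $Z$. Then $x_*\cM$ is a locally free $\cO_{\C^n}[[\hbar]]$-module of
finite rank outside of an analytic subset of codimension at least three.
Kashiwara and Vilonen \cite{KV} proved that the direct image of a reflexive
coherent $\cO[[\hbar]]$-module across such a subset is coherent. So $\cM$ is
coherent.

Since $\cM/\hbar\cM$ embeds in $j_*(L_0\otimes N)$, we have a). Since
$\cM=j_*j^*\cM$, a self-extension of $\cM$ which splits on $U$ splits on $X$.
After inverting $\hbar$, the local endomorphisms of a simple module are the
constants and its higher local Ext's vanish. So the rank in b) is at most
$b_1(Z_{reg})$. This equals $b_1(\widetilde Z)=2q$, because $Z$ is smooth in
codimension one and the exceptional divisors of a resolution have independent
classes.

\medskip

The sheaves $F=\cM/\hbar\cM$ have $\ch_n(F)=[Z]$ and $\ch_{n+1}(F)=0$. Indeed, the
latter class comes from $H_{2n-2}(Z,\Q)$, which injects into $H^2(Z_{reg},\Q)$,
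and there it equals $c_1(L_0)-K/2$.

More generally, let $F$ be a pure twisted sheaf with cycle $Z_b$, where
$b\in B^\circ$, and suppose that its reflexive hull $L$ on the smooth locus has
rational Chern class $K/2$. For a fixed sufficiently divisible $m$, the bundle
$L^m\otimes K^{-m/2}$ is untwisted and is the restriction of a unique point
$\phi(F)\in\mathrm{Pic}^0(\widetilde Z_b)$. Every point of $P^\circ$ is obtained
in this way from a sheaf of Lemma 3.

Fix a twisted vector bundle $G$ with $c_1(G)=0$. One obtains it from any twisted
bundle by taking many copies and tensoring one of them with a line bundle. We
use Gieseker stability with respect to $\chi(G^\vee\otimes F(k))$. Semistable
sheaves with given Chern character form a stack $[Q/GL_N]$ with a projective good
moduli space \cite{Si,Y}. The sheaves of Lemma 3 are stable, since their cycles
are reduced and irreducible.

Let $\cC$ be the dg category of perfect $\cA$-modules, and let $\cC_k$ be the
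idempotent completion of $\cC\otimes_RR/\hbar^k$. The functor
$\cC_1\to D^b(X,\alpha)$ is fully faithful. A generator $E$ of the target can be
seen as a perfect $\cA$-module. Its derived reduction is the cone of a map
$E[-1]\to E[1]$; this map is nilpotent, so the cone is again a generator. Hence
$\cC_1=D^b(X,\alpha)$, and every $\cC_k$ is smooth and proper over $R/\hbar^k$. By
To\"en and Vaqui\'e \cite{TV}, the objects of $\cC_k$ whose reductions are
semistable sheaves with a given Chern character form an algebraic stack $\fX_k$.
These stacks are compatible nilpotent thickenings of $\fX_1=[Q/GL_N]$, and so
define a formal stack $\fX$. Let $\fX^{rig}$ be its rigidification by the
scalars.

\medskip

{\bf Proposition 4:} {\it For the Chern character of some sheaf of Lemma 3,
there is a normal formal Deligne--Mumford stack $\fN'$, proper and flat of
relative dimension $2q$ over $R$, with a morphism $\fN'\to\fX^{rig}$. After a base
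change $\hbar=s^e$, its coarse space is dominated birationally by a formal scheme
$\fM$ as in Lemma 2. The special fiber $Y$ of $\fM$ has a component $S$ on which
$\phi$ defines a dominant rational map to $P^\circ$.}

\medskip

{\it Proof:} Over an affine open subset of the good moduli space, $\fX_1$ has no
higher coherent cohomology. So the $GL_N$-torsor $Q$ lifts to all the $\fX_k$,
with affine total spaces $\mathrm{Spec}\,A_k$. Let $A$ be the direct sum of the
inverse limits of the isotypic components of the $A_k$. By linear reductivity,
$A^{GL_N}$ is topologically of finite type over $R$, the algebra $A$ is finitely
generated over it, and $A/\hbar^k=A_k$. The formal schemes
$\mathrm{Spf}\,A^{GL_N}$ glue to a good moduli space for $\fX$ with projective
special fiber. Shrinking the chart is a regular base change, so the canonical
constructions below can be made on the stacks $[\mathrm{Spec}\,A/GL_N]$ and glued.

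Normalize the reduced $R$-flat part of $\fX^{rig}$. A module $\cM$ of Lemma 3 is
an $R$-point of $\fX$, and the tangent space to the generic fiber at this point is
$\mathrm{Ext}^1(\cM,\cM)[\hbar^{-1}]$. So $\cM/\hbar\cM$ lifts to a connected
component of the normalization of relative dimension at most $2q$. As the Chern
character varies there are countably many such components, and their special
fibers have countably many irreducible components. On each of the latter $\phi$
is defined on a constructible subset, and the images cover $P^\circ$. Hence one
image is dense. As $\dim P^\circ=2q$, the corresponding irreducible component has
dimension $2q$, and $\phi$ is defined at its general point.

Take the connected component that contains it. Its stable locus is dense. The
theorem of Edidin and Rydh \cite{ER} transforms it, by a canonical sequence of
saturated blow-ups, into a Deligne--Mumford stack $\fN'$. The stable locus is
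unchanged, and the good moduli space undergoes a sequence of blow-ups. We obtain
$\fM$ from the coarse space by Temkin's resolution \cite{T}, followed by toroidal
semistable reduction. None of these operations affects the projectivity of the
special fiber.

\medskip

Let $\cE$ be the universal sheaf and $F$ one of its members. If
$u\in H^*(X,\C)$ satisfies $\int\ch(F)u=0$, then the degree two part of
$\int_X\ch(\cE)u$ descends to $\fX_1^{rig}$. It gives a class on the coarse space
of $\fN'$, hence a class $\mu(u)\in H^2(Y,\C)$. We shall use
$$\tau=\mu(\gamma),\qquad\theta=-\mu(h^{n-1}),\qquad
\lambda=\mu(\sigma\bar\sigma h^{n-1}).$$
The class $\tau$ is of type $(2,0)$ on each component of $Y$. On $S$ it depends
only on the cycle $\ch_{n+1}(\cE)$ over the generic point, which by Riemann--Roch
is the direct image of $c_1(L)-K/2$. So it is $1/m$ times the pullback of the form
$\tau$ of $P^\circ$. This constant plays no role, and we keep the same letter. In
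particular $K_S$ is effective.

\medskip

{\bf Proposition 5:} {\it Let $\nu$ be outside of a countable set. There is a real
class $u_0\in H^{n+1,n+1}(X)$ such that every line bundle $\mathcal L$ on $\fM$
satisfies}
$$\int_Yc_1(\mathcal L)\,(\theta+\mu(u_0))\,(\tau\bar\tau)^{q-1}=
\int_Yc_1(\mathcal L)\,\lambda\,(\tau\bar\tau)^{q-1}=0 .$$

{\it Proof:} Let $\cD$ be a dg category over $R_2=R/\hbar^2$, with reduction
$\cD_1$. Tensor its Hochschild complex over $\C$ along the map
$HH(R_2)\to\C\oplus\C\,d\hbar$, where $d\hbar$ has homological degree one. The
result is an extension of $HH(\cD_1)$ by $HH(\cD_1)[1]$. The connecting map
$$\delta:HH_j(\cD_1)\to HH_{j-2}(\cD_1)$$
commutes with $R_2$-linear functors and satisfies the Leibniz rule. It is the
Kodaira--Spencer operator, that is, contraction with the class of the deformation
in $HH^2(\cD_1)$; see \cite{PVV}. By \cite{CRV}, the
Hochschild--Kostant--Rosenberg isomorphism twisted by $\sqrt{td_X}$ turns this
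contraction into that of polyvector fields with forms. So for $\cC_2$ formula
(\ref{xi}) gives
\begin{equation}\label{dg}
\delta\gamma=a\,h^{n-1}+(\beta+a'\nu\bar\sigma)\gamma .
\end{equation}

Let $\fN$ be a regular formal Deligne--Mumford stack, proper and birational over
$\fM$ and mapping to $\fN'$, such that $\fN_1=\mathrm{div}(\hbar)=\sum m_iN_i$ has
normal crossing support. Let $\Omega$ be the restriction to $\fN_1$ of the
continuous cotangent bundle of $\fN$ over $\C$; it has rank $2q+1$. The cotangent
complex of $\fN_1$ is $\mathbb L=[\cO\stackrel{d\hbar}{\to}\Omega]$. For the
scheme-theoretic charts of $\fN\otimes R_2$, the Hochschild--Kostant--Rosenberg
theorem identifies the above extension with the sum over $p$ of the triangles
\begin{equation}\label{tri}
\wedge^{p-1}\mathbb L\ \stackrel{d\hbar}{\longrightarrow}\ \wedge^p\Omega\
\longrightarrow\ \wedge^p\mathbb L\ \stackrel{\delta}{\longrightarrow}\
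\wedge^{p-1}\mathbb L[1],
\end{equation}
shifted by $p$.

The universal object $\cE$ exists only on a gerbe over $\fN$, but
$$(E,E')\mapsto R\mathrm{Hom}(\cE,E)\otimes R\mathrm{Hom}(E',\cE)$$
is a well-defined functor $\Psi$ from $\cC_2\otimes\cC_2^{op}$ to perfect complexes
on $\fN\otimes R_2$. Choose $\gamma'\in HH_0(\cC_1^{op})$ whose pairing with $F$ is
$1$. Let $\tau_1\in H^0(\wedge^2\mathbb L)$ be the component of
$\Psi(\gamma\otimes\gamma')$. Then $\omega_1=\delta\tau_1\in H^1(\mathbb L)$ is the
component of $\Psi(\delta\gamma\otimes\gamma'+\gamma\otimes\delta\gamma')$.

We can compute these classes on a smooth projective cover of $N_i$ over which the
gerbe is trivial. There each factor of $\Psi$ acts through the Mukai vector of its
kernel \cite{MS}. The term with $\delta\gamma'$ contributes only in degrees at
least four, and the pairing of $\delta\gamma$ with $F$ is zero. By (\ref{dg}) we
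find that, up to non-zero constants independent of $i$, the classes $\tau_1$ and
$\omega_1$ restrict on $N_i$ to
$$\tau\qquad\mbox{and}\qquad\theta+\mu(u)-(a'\nu/a)\,\mu(\bar\sigma\gamma).$$
Here $u\in H^{n+1,n+1}(X)$ collects the terms coming from $\beta$ and from the Todd
class, and does not depend on $\nu$. All our sheaves have $\ch_n=[Z]$, so their
supports are lagrangian. The class $\mu(\sigma^2\bar\sigma y)$ is represented by the
fiber integral over the supports. This is a $(1,1)$-current containing two
holomorphic differentials from the base, hence zero. Thus
$\mu(\bar\sigma\gamma)=\lambda$ on $N_i$.

Now $q\tau_1^{q-1}\omega_1=\delta(\tau_1^q)$, so by (\ref{tri}) the class
$d\hbar\wedge\tau_1^{q-1}\omega_1$ vanishes in $H^1(\wedge^{2q}\Omega)$. Since
$\mathcal L$ is defined on $\fN$, its Chern class lies in $H^1(\Omega)$. Multiply by
it and by the image of $\bar\tau^{q-1}$ in $H^{2q-2}(\cO_{\fN_1})$, and take the
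trace on the dualizing sheaf $\wedge^{2q+1}\Omega$. As $d\hbar/\hbar$ has residue
$m_i$ along $N_i$, we get
$$\sum_im_i\int_{N_i}c_1(\mathcal L)\,\omega_1\,(\tau\bar\tau)^{q-1}=0 .$$
The cycle $\sum m_iN_i$ maps to a positive multiple of $[Y]$. So this is a relation
$I+\nu I'=0$, where $I$ and $I'$ belong to the countable field generated by $a$,
$a'$ and the coordinates of $\sigma,\gamma,u$ and their conjugates in a rational
basis of $H^*(X)$. This field is independent of $\nu$. If $\nu$ is outside of it,
then $I=I'=0$. It remains to take real parts, with $u_0=\mathrm{Re}\,u$.

\medskip

We can now state and prove the main result. Recall that a normal variety is
symplectic if its smooth locus carries a symplectic form which extends
holomorphically to a resolution.

\medskip

{\bf Theorem 6:} {\it Let $X$ be a projective holomorphic symplectic manifold.
Let $B$ be the normalized base of a complete family of lagrangian subvarieties of
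$X$, whose general member satisfies {\rm(S)} and {\rm(W)}. Then $(P^\circ,\tau)$ is
an open subset of a projective symplectic variety $P$ with $\Q$-factorial terminal
singularities, and $P^\circ\to B^\circ$ extends to a lagrangian fibration $P\to B$.}

\medskip

{\it Proof:} As in \cite{Sa,LLX}, take a smooth compactification of $P^\circ$ over
$B$ and run the minimal model program over $B$. By \cite{HX} it ends with a good
minimal model $P$, which is $\Q$-factorial and terminal and contains $P^\circ$. Let
$g:P\to B_1$ be the map to the relative canonical model; $B_1$ is birational to
$B$. Then $K_P=\mathrm{div}(\tau^q)=g^*D$, where $D$ is an effective $\Q$-Cartier
divisor, ample over $B$. We have to prove that $D=0$.

We first produce nef classes on $Y$. Let $p(k)$ be the Hilbert polynomial and $d(k)$
the first Chern class of the determinant of cohomology of $G^\vee\otimes\cE(k)$. For
$k'\gg k\gg0$, the class $d(k')/p(k')-d(k)/p(k)$ is the polarization of the moduli
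space in Simpson's construction. Expand it by Riemann--Roch, using that $c_1(G)$,
$c_1(X)$ and $\ch_{n+1}(F)$ vanish. A positive multiple of it takes the form
\begin{equation}\label{nef}
\theta+\mu(u_k)+\varepsilon_k,\qquad u_k\in H^{n+1,n+1}(X,\Q),\qquad
\varepsilon_k\to0\ \mbox{ as }k\to\infty .
\end{equation}

The form $\sigma$ is non-zero on every $(n+1)$-dimensional tangent subspace. So
$\sigma\bar\sigma h^{n-1}$ is uniformly positive on such subspaces. Given a real
$u\in H^{n+1,n+1}(X)$ and a large $C$, fiber integration over the supports therefore
represents $C\lambda-\mu(u)$, on each component of $Y$, by a closed positive current
bounded by a multiple of the fiber integral of $h^{n+1}$. The latter has continuous
potentials. So our current has no Lelong numbers, and its class is nef by Demailly's
regularization theorem. Adding such classes and small multiples of $H$ to
(\ref{nef}), we obtain nef classes
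$$\omega_k=\theta+\mu(u_0)+C_k\lambda+\varepsilon'_k$$
with $\varepsilon'_k$ nef and tending to zero. The class
$\Gamma_k=\omega_k(\tau\bar\tau)^{q-1}$ is non-negative on all subvarieties of
dimension $2q-1$. However large $C_k$ may be, Proposition 5 gives
\begin{equation}\label{zero}
\int_YK_\fM\cdot\Gamma_k\ \longrightarrow\ 0 .
\end{equation}

Next we check that Lemma 1 applies to all the $\omega_k$ with $c=1/m^2$, on any model
of $S$ on which $\phi$ is a morphism. On a general fiber $S_b$ the support is
constant, so $\mu(u_0)$ and $\lambda$ vanish. Let $T\to S_b$ be a smooth complete
curve over which the family $\cE$ exists. A general linear section $T'\subset Z_b$
of dimension one lies in the smooth locus. The restriction of $\cE$ to $T'\times T$
is torsion free of rank one, so it is $L\otimes I_W$ with $W$ finite. By
Riemann--Roch,
$$\theta\cdot T=-\tfrac12\,(c_1(L)-K/2)^2+\mathrm{length}\,W\ \geq\
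m^{-2}\,\phi^*\vartheta\cdot T,$$
as required.

Let $A$ be an ample $\Q$-divisor on $B_1$, so small that $H-\phi^*g^*A$ is
$\Q$-effective on a model of $S$. For rational $t>0$ and divisible $j$, let $M_{t,j}$
be $1/j$ times the moving part of $|j(D+tA)|$, on a model of $B_1$ where it is free.
Let $S'$ be a smooth model of $S$ that maps to this model and to $P$. Since $P$ is
terminal, $K_{S'}\geq\phi^*K_P$, and so $K_{S'}+tH-M_{t,j}$ is $\Q$-effective. Lemmas
1 and 2 give
$$c_1\,M_{t,j}\cdot\ell^{q-1}\ \leq\ \int_{S'}M_{t,j}\cdot\Gamma_k\ \leq\
\int_Y(K_\fM+tH)\cdot\Gamma_k,$$
with a constant $c_1>0$ independent of $j,t,k$.

Let $j\to\infty$, then $t\to0$, and then $k\to\infty$. By (\ref{zero}), the positive
part of the divisorial Zariski decomposition of $D$, taken on a resolution of $B_1$,
has degree zero against $\ell^{q-1}$. This part is effective, so it is exceptional
over $B$. It also lies in the closed movable cone, so it is zero. By \cite{N}, the
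divisor $D$ has numerical dimension zero, and hence so does $K_P$.

By Druel's theorem \cite{D}, the absolute minimal model program with scaling for $P$
ends with a terminal variety $P'$ with $K_{P'}=0$. It contracts all the components of
$\mathrm{div}(\tau^q)$ and leaves $P^\circ$ unchanged. Let $H'$ be ample on $P'$. On
a common resolution of $P$ and $P'$, the pullback of $D$ is exceptional over $P'$.
The class $H'(\tau\bar\tau)^{q-1}$ comes from $P'$, because $P'$ has rational
singularities. Hence $D\cdot H'(\tau\bar\tau)^{q-1}=0$. As $H'$ is ample on the fibers
of $P^\circ$, Lemma 1 gives $D\cdot\ell^{q-1}=0$.

So $D$ is effective, exceptional over $B$ and ample over $B$. By the negativity lemma
$D=0$ and $B_1=B$. Thus $\tau$ is non-degenerate on the smooth locus of $P$, and the
theorem is proved.

\medskip

{\bf Corollary 7:} {\it In the situation of Theorem 6:

a) there is a boundary $\Delta$ with $(B,\Delta)$ klt and $K_B+\Delta\sim_\Q0$; in
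particular $B$ has rational singularities and non-positive Kodaira dimension;

b) if $X$ is irreducible symplectic with transcendental lattice $T(X)$, then
$b_2(P)\geq\mathrm{rk}\,T(X)+2$; so $b_2(P)>b_2(X)$ when $X$ has Picard number one.}

\medskip

{\it Proof:} Part a) is Ambro's theorem \cite{Am} on the base of a fibration of a klt
variety with trivial canonical class. For b), the map
$x\mapsto\int\mathcal P\,x\,h^{n-1}$ is a morphism of Hodge structures from $T(X)_\Q$
to the second cohomology of a resolution of $P$. By the computation in the Fact it
does not kill $\sigma$, so it is injective. Its image is transcendental, hence comes
from $P$. Moreover $P$ has Picard number at least two.

\medskip

{\bf Remark 8:} Smoothness in codimension one cannot be dropped. Let $X$ be the
double plane branched along a general sextic. The preimages of the tangent lines to
the sextic form a complete family of nodal curves of geometric genus one. Its base is
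the sextic itself, of genus ten, so the conclusion of Corollary 7 fails.

On the other hand, the second half of (S) and condition (W) serve only to construct
the modules of Lemma 3. The theorem therefore holds for any complete family whose
general member is smooth in codimension one and carries such modules. When (W) fails
they do not exist, even for smooth $Z$, and we do not know whether the relative Picard
variety still has a symplectic compactification.

\end{document}
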